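\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\X}{{\mathcal X}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\op}{{\mathrm{op}}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\EE}{\mathbb E}
\DeclareMathOperator{\aut}{Aut}
\DeclareMathOperator{\iso}{Iso}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Antisymmetric coherent configurations and tournaments]{Definable sets of
antisymmetric coherent configurations and isomorphism test for arbitrary tournaments}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A primitive antisymmetric coherent configuration has a base of size at most~$3$ if it is
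schurian, and this yields a polynomial-time isomorphism test for schurian tournaments.
We obtain a substitute that does not need schurity: in a primitive antisymmetric coherent
configuration of degree $n$ and large enough arity, $O(\log\log n)$ points define a set of
size at most $n^{1-\delta}$ from which all other points are recovered in portions of at most
that size. As a consequence, isomorphism of arbitrary tournaments can be tested in time
$n^{O(\log\log n)}$. The previous bound, proved by Babai and Luks in 1983, was $n^{O(\log n)}$.
\end{abstract}
\maketitle

\section{Introduction}
Let $\X$ be a primitive antisymmetric coherent configuration on a set $\Omega$ of $n$ points
(the definitions are recalled in Section~\ref{s:cc}). Ponomarenko~\cite{P} proved that if $\X$
is schurian, then it has a base of size at most~$3$. His proof goes through the structure of
primitive solvable groups, so it does not apply to a configuration with few automorphisms.
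Our aim is to remove the schurity assumption. For this we use configurations of arity about
$\log\log n$ and relax the notion of a base.

Given $\Gamma\subset\Omega$, call points $x,y\notin\Gamma$ {\it $\Gamma$-twins} if the pairs
$(\gamma,x)$ and $(\gamma,y)$ have the same color for all $\gamma\in\Gamma$. For a number $h$,
let $\Gamma^+$ be the union of $\Gamma$ and all classes of $\Gamma$-twins of size at most~$h$.
A nonempty set $\Gamma$ is an {\it $h$-base} if $|\Gamma|\le h$ and the chain
$\Gamma\subset\Gamma^+\subset\Gamma^{++}\subset\cdots$ reaches~$\Omega$. In an $m$-ary
configuration, a set $\Gamma$ is {\it definable} over points $a_1,\ldots,a_j$, $j<m$, if the
color of $(a_1,\ldots,a_j,x)$ determines whether $x\in\Gamma$.

\begin{theorem}\label{t:base}
There are constants $c_0,\delta>0$ such that any primitive antisymmetric $m$-ary coherent
configuration of degree $n\ge c_0$ with $m\ge c_0\log\log n$ has an $n^{1-\delta}$-base
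definable over fewer than $m$ points.
\end{theorem}

This is deduced from the following statement, whose proof takes most of the paper.

\begin{theorem}\label{t:gap}
There are constants $c_0,\eps>0$ such that in any primitive antisymmetric $m$-ary coherent
configuration of degree $n\ge c_0$ with $m\ge c_0\log\log n$, some set $\Gamma$ with
$n^{\eps}<|\Gamma|<n^{1-\eps}$ is definable over fewer than $m$ points.
\end{theorem}

The known arguments for antisymmetric configurations shrink a color class by a constant factor
for each fixed point, and so need about $\log n$ points. The constant was improved in the
theory of $m$-schemes, see \cite{IKS,Guo}. Antisymmetry cannot be omitted from
Theorem~\ref{t:gap}: for the symplectic group on the nonzero vectors of $\mathbb F_2^{2d}$, the
number of points needed is of order $\log n$.

Our application is to the isomorphism problem for tournaments. Babai and Luks~\cite{BL} solved
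it in time $n^{O(\log n)}$, and this has remained the best general bound (see \cite{RS,N}; a
recent preprint~\cite{HJ} obtains the same bound for all graphs). Polynomial-time tests are
known for schurian tournaments~\cite{P}, for $k$-spanning tournaments with fixed
$k$~\cite{APR}, for bounded twin-width~\cite{GN}, for bounded VC dimension~\cite{RS}, and for
every proper hereditary class~\cite{N}. The next theorem has no assumption on the input.

\begin{theorem}\label{t:iso}
For any two colored tournaments $T$ and $T'$ on $n$ vertices, the set $\iso(T,T')$, and in
particular the group $\aut(T)$, can be found by a deterministic algorithm in time
$n^{O(\log\log n)}$.
\end{theorem}

Combined with~\cite{P}, it gives a bound in which only the non-schurian sections contribute a
superpolynomial factor. For schurian tournaments this bound is polynomial.

\begin{theorem}\label{t:w}
Let $w\ge 4$. If each primitive section of the coherent configuration of $T$ is schurian or has
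degree at most $w$, then $\iso(T,T')$ can be found in time $w^{O(\log\log w)}n^{O(1)}$.
\end{theorem}

We do not obtain a polynomial bound for all tournaments. The factor $\log\log n$ has a single
source, the iteration in Lemma~\ref{l:growth}; every other step of the proof of
Theorem~\ref{t:gap} adds a bounded number of points. That proof is by compactness, and we do not
compute the constants.

The paper is arranged as follows. Section~\ref{s:cc} contains the background. In
Sections~\ref{s:gap}--\ref{s:two} we study a sequence of counterexamples to
Theorem~\ref{t:gap}. The main observation (Section~\ref{s:small}) is that a definable family of
almost orthogonal functions would make the number of color classes grow doubly exponentially
with the number of fixed points. Hence there is no such family. This forces a rigid structure
resembling a bilinear form (Sections~\ref{s:strong} and~\ref{s:two}). In Section~\ref{s:proofs}
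we show that such a structure has a symmetric non-reflexive basis relation, and then prove the
four theorems.

Several tools are adapted from model theory. The rank of Section~\ref{s:gap} is the coarse
pseudofinite dimension~\cite{H13}. Lemmas~\ref{l:ind} and~\ref{l:avg} are analogs of the
independence and stationarity theorems of~\cite{H12,PS} and of Tao's algebraic regularity
lemma~\cite{T}, for which Tao also gave a spectral proof; see~\cite{CH} for a Hilbert space
approach. Corollary~\ref{c:pure} is a form of $3$-uniqueness~\cite{HG}, and the proof of
Lemma~\ref{l:F1} uses the octahedral norm of Gowers~\cite{G}. Eigenspaces of bounded dimension
were applied to tournaments in~\cite{N}. The group-theoretic part of the algorithm follows
\cite{BL,M,APR}.\medskip

{\bf Notation.}
Logarithms are to base $2$. Concatenation of tuples is written as $uv$ or $(u,v)$. We write
$[\,\cdot\,]$ for the indicator of a condition.

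The symbol $\EE$ denotes a uniform average; unless a range is shown, each point variable runs
over~$\Omega$. The space $L^2(U)$ consists of the real functions on $U$, with
$\|f\|^2=\EE_{u\in U}f(u)^2$.

A function $K$ on $V\times U$ is also called a {\it kernel}. It acts from $L^2(U)$ to $L^2(V)$ by
$Kf(v)=\EE_{u\in U}K(v,u)f(u)$. Its operator norm is $\|K\|_\op$, and
$\|K\|_\op^2\le\tr K^*K=\|K\|^2$.

\section{Coherent configurations}\label{s:cc}

\subsection{Definitions}
Let $m\ge3$. An {\it $m$-ary coherent configuration} on $\Omega$ consists of partitions of the
sets $\Omega^j$, $0\le j\le m$, into classes called {\it types} (or colors), such that for any
$u,v\in\Omega^j$ of the same type:
\begin{enumerate}
\item[(C1)] $u_i=u_k$ if and only if $v_i=v_k$;
\item[(C2)] $(u_{i_1},\ldots,u_{i_l})$ and $(v_{i_1},\ldots,v_{i_l})$ have the same type for any
indices $i_1,\ldots,i_l$, $l\le m$;
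\item[(C3)] if $j<m$, then $|\{x:ux\in\tau\}|=|\{x:vx\in\tau\}|$ for each type
$\tau\subset\Omega^{j+1}$.
\end{enumerate}
The types of pairs are the {\it basis relations} of an ordinary coherent configuration, for
which we use the terminology and elementary facts of \cite[Section~2]{P}. The configuration is
{\it homogeneous} if all points have the same type. It is {\it primitive} if, in addition, no
nontrivial equivalence relation is a union of basis relations. It is {\it antisymmetric} if
$(x,y)$ and $(y,x)$ have different types for $x\ne y$. An ordinary coherent configuration is
{\it schurian} if its basis relations are the orbits of a permutation group on pairs. Its
{\it sections} are the configurations obtained from it by repeated restrictions and quotients.
They inherit antisymmetry and schurity.

Let $\X$ be homogeneous and antisymmetric. From each pair $\{s,s^*\}$ of mutually transposed
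non-reflexive basis relations choose one, say $s$, and put $S=1$ on $s$ and $S=-1$ on~$s^*$. Put
$S=0$ on the diagonal. We call $S$ a {\it sign matrix} of~$\X$. Its row and column sums are zero,
since $s$ and $s^*$ have equal valencies.

\subsection{Definable functions and subspaces}
Let $A$ be a tuple. Tuples $u,v$ have the same {\it $A$-type} if $Au$ and $Av$ have the same
type. The $A$-types of points are called {\it $A$-fibers}. A function on $\Omega^r$ is
{\it $A$-definable} if it is constant on $A$-types, and a set is $A$-definable if its indicator
is. We omit $A$ when it is empty. By (C1)--(C3), $A$-definable functions are closed under
adding and renaming variables, pointwise operations, and summation over a variable, as long as
the arity $m$ is not exceeded.

If $A'$ has the type of $A$, then each $A$-definable function $F$ has a {\it copy} $F'$ over
$A'$, given by $F'(u')=F(u)$ when $A'u'$ and $Au$ have the same type. Taking copies commutes with
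the above operations. All the copies together form a definable function of $(A',u')$, which we
set to zero for $A'$ of other types.

A subspace of $\RR^{\Omega^r}$ is {\it $A$-definable} if the matrix of the orthogonal projection
onto it is. The $A$-definable matrices are closed under products and transposition. Hence their
ranges, and the eigenspaces of the symmetric ones, are $A$-definable. Let $W_1,W_2$ be
$A$-definable subspaces with projections $P_1,P_2$. Then $W_1+W_2$ and the span $W_1W_2$ of
pointwise products are $A$-definable, being the ranges of $P_1+P_2$ and of the entrywise product
of $P_1$ and~$P_2$. A copy of a subspace has the same dimension, because dimension is a trace.

\subsection{Tournaments}\label{ss:tour}
A {\it colored tournament} $T$ may have colors on vertices and arcs. We view it as a coloring
$T(x,y)$ of $\Omega^2$ in which the diagonal has its own colors and $T(x,y)\ne T(y,x)$ for
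$x\ne y$. Thus an antisymmetric coherent configuration with named basis relations is a colored
tournament. The subtournament on a set $\Gamma$ is denoted by~$T_\Gamma$.

Color each tuple $u$ of length at most $m$ by the array $T(u_i,u_k)$, and refine the colors by
the data in (C2) and (C3) until they are stable. For $m\le n$ this Weisfeiler--Leman procedure
takes time $n^{O(m)}$. It produces an antisymmetric $m$-ary coherent configuration $\X_m(T)$,
and names for its types that are preserved by all isomorphisms of tournaments. The
{\it coherent configuration of $T$} is the output of the classical procedure on pairs.

A {\it coset} is a set of bijections that is empty or has the form $Gf$ for a permutation group
$G$; it is given by $f$ and generators of~$G$. We call it {\it solvable} if it is empty or $G$ is
solvable. The group $\aut(T)$ has no involutions, so $\iso(T,T')$ is a solvable coset
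by~\cite{FT}. The following statement is \cite[Corollary~3.6]{BL} for digraphs and is due to
Miller~\cite{M} for hypergraphs; see \cite[Section~2]{RS} for the formulation with solvable
groups.

\begin{theorem}\label{t:solv}
Given two colored digraphs, or two hypergraphs, and a solvable coset of bijections between their
vertex sets, one can find in polynomial time all isomorphisms that belong to this coset.\qed
\end{theorem}

\section{Configurations with a gap}\label{s:gap}

\subsection{The standing assumption}
From here to the end of Subsection~\ref{ss:gap} we assume that Theorem~\ref{t:gap} is false.
Then for each integer $i\ge4$ there is a primitive antisymmetric $m$-ary coherent configuration
of degree $n\ge2^i$ with $m\ge i\log\log n$ such that, with $Q=n^{1/i}$,
\begin{equation}\label{e:gap}
|\Gamma|\le Q\quad\text{or}\quad|\Gamma|\ge n/Q
\end{equation}
for each $\Gamma\subset\Omega$ definable over fewer than $m$ points.

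Fix a nonprincipal ultrafilter on the indices~$i$. All objects below are sequences indexed
by~$i$, and all assertions are meant for a set of indices in the ultrafilter. A real quantity
$\lambda$ is {\it moderate} if the ultralimit of $\log|\lambda|/\log n$ is at most~$0$. It is
{\it negligible} if this limit is negative or $-\infty$, that is, if $|\lambda|\le n^{-c}$ for a
constant $c>0$. Thus $Q$ is moderate, the inverse of a non-negligible quantity is moderate, and
a moderate multiple of a negligible quantity is negligible. We write $\lambda\approx\mu$ if
$\lambda-\mu$ is negligible. A function is moderate if its maximum modulus is.

An estimate proved for all sequences of objects of some kind is uniform in these objects,
because one can take the worst object for each~$i$. We use this without further comment.

Tuples have length independent of~$i$ unless they are called {\it long}. A long tuple may have
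any length up to $m/2+O(1)$. Since $m\to\infty$, our arguments never exceed the arity.

\subsection{Rank}
Let $A$ be a long tuple. Call an $A$-fiber {\it small} if it has at most $Q$ points, and
{\it large} otherwise. Let $\cl(A)$ be the union of the small fibers. Adding them one at a time
and using \eqref{e:gap} and $2Q<n/Q$, we see that $|\cl(A)|\le Q$. There are at most $Q$ large
fibers. So the number of $A$-types in $\Omega^r$ is at most $(2Q)^r$.

For $u\in\Omega^r$ let $\rk(u/A)$ be the number of $j$ with $u_j\notin\cl(Au_1\cdots u_{j-1})$.
The size of the $A$-type of $u$ is the product over $j$ of the sizes of the
$Au_1\cdots u_{j-1}$-fibers of~$u_j$. Hence it equals $n^{\rk(u/A)}$ up to a factor between
$Q^{-r}$ and~$Q^r$. In particular, the rank does not depend on the order of the entries. It does
not increase when $A$ is extended, and
$$
\rk(uv/A)=\rk(u/A)+\rk(v/Au).
$$
A tuple is {\it free over $A$} if its rank over $A$ equals its length. Tuples $u,v$ are
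{\it independent over $A$} if $\rk(u/Av)=\rk(u/A)$; this is symmetric in $u$ and~$v$. We record
three properties.
\begin{enumerate}
\item[(R1)] The tuples that are not free over $A$ have negligible density in $\Omega^r$, and
each free $A$-type has non-negligible density. So a moderate $A$-definable function has
negligible norm if and only if it is negligible on all tuples free over~$A$.
\item[(R2)] In an $A$-type $U$, the tuples not independent of a given $v$ over $A$ have
negligible density. The $Av$-type of any other tuple of $U$ has non-negligible density in~$U$.
\item[(R3)] Any two distinct points form a free pair; equivalently, $\cl(x)=\{x\}$.
\end{enumerate}
The first two follow from the above estimates for the number and sizes of types. For the third,
$\rk(xy)=1$ is a definable equivalence relation with classes of size at most $Q$, and the
configuration is primitive.

\section{Definable subspaces of small dimension}\label{s:small}

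\begin{theorem}\label{t:small}
For any tuple $A$ and any fixed $r$, each $A$-definable subspace of $\RR^{\Omega^r}$ of
dimension at most $n^{1/6}$ has moderate dimension.
\end{theorem}

The proof is completed at the end of the section. We first state what the conclusion gives.

\begin{lemma}\label{l:mix}
Suppose that Theorem~\ref{t:small} holds for given $A$ and $r$. Then among the subspaces in that
theorem there is a largest one, $L_A$. It consists of all functions constant on the classes of
an $A$-definable equivalence relation $\equiv_A$ on $\Omega^r$, and each class lies in one
$A$-type.

Let $\pi_A$ be the operator of averaging over these classes. If $U\subset\Omega^r$ and
$V\subset\Omega^{r'}$ are $A$-definable and $K$ is a moderate $A$-definable kernel on
$V\times U$, then $\|K(1-\pi_A)\|_\op\approx0$.
\end{lemma}
\begin{proof}
Sums and products of two subspaces of moderate dimension have moderate dimension. So an
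$A$-definable subspace $L_A$ of the greatest dimension not exceeding $n^{1/6}$ contains all the
others and is closed under products. It contains the indicators of the $A$-types. A unital
algebra of real functions on a finite set consists of the functions constant on the classes of
an equivalence relation. This relation is the support of the projection matrix, so it is
$A$-definable.

The operator $(1-\pi_A)K^*K(1-\pi_A)$ is positive semidefinite, $A$-definable, and has moderate
trace. The eigenspace of a positive eigenvalue is $A$-definable and orthogonal to $L_A$, so its
dimension exceeds $n^{1/6}$. Hence the eigenvalue is negligible.
\end{proof}

Call a family of functions {\it almost orthogonal} if their norms are non-negligible and their
pairwise inner products are negligible. An {\it $A$-box} is a Cartesian product of large
$A$-fibers.

\begin{lemma}\label{l:growth}
Let $\Delta$ be a large $B$-fiber. There are no $B$-definable functions $\psi$ on
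$\Delta\times\Delta$ and $\Phi$ on $\Delta^t\times\Delta$ such that
\begin{enumerate}
\item $\psi$ is moderate, and the functions $\psi(\cdot,x)$, $x\in\Delta$, are almost orthogonal
in $L^2(\Delta)$;
\item for each long tuple $A$ containing $B$ and each $A$-box $X\subset\Delta^t$, the functions
$\Phi(\cdot,x)$, $x\in\Delta\setminus\cl(A)$, are almost orthogonal in $L^2(X)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose they exist. After normalization, the inner products in (2) have modulus at most $n^{-c}$
for a constant $c>0$. Take an integer $p\ge2/c$, and replace $t$ by $pt$ and $\Phi$ by the
function $\prod_{j=1}^p\Phi(s^{j},x)$ of $(s^1,\ldots,s^p,x)$. Averages over a box factorize, so
the normalized inner products are now at most $n^{-2}$ in modulus. By diagonal dominance, the
functions in (2) are linearly independent on each box.

Let $k=k(A)$ be the number of large $A$-fibers in~$\Delta$. As $Y$ runs over these fibers, the
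$k$ functions $\sum_{x\in Y}\Phi(\cdot,x)$ are $A$-definable and linearly independent on each
box. So each of the $k^t$ boxes contains at least $k$ different $A$-types, and $\Delta^t$
contains at least $k^{t+1}$ of them. Counting types one coordinate at a time, we find an
extension $A'$ of $A$ by fewer than $t$ points such that $\Delta$ contains at least $k^{1+1/t}$
different $A'$-fibers.

Next, for any long $A$ containing $B$, the number of small $A$-fibers in $\Delta$ is at most
$k(A)$. Indeed, the functions $\psi(\cdot,x)$ with $x\in\Delta\cap\cl(A)$ remain almost
orthogonal on $\Delta\setminus\cl(A)$. There are at most $Q$ of them, so they are linearly
independent there. Their sums over the small fibers are thus linearly independent
$A$-definable functions on $\Delta\setminus\cl(A)$.

It follows that $k(A')\ge k^{1+1/t}/2$, which is at least $k^{1+1/(2t)}$ if $k\ge4^t$. It also
follows that $k(A)\ge4^t$ when $A$ consists of $B$ and $4^t$ distinct points of~$\Delta$.
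Starting from such a tuple, we reach $k>n$ after $O(\log\log n)$ extensions, where the constant
depends only on~$t$. As $m\ge i\log\log n$, all the tuples used have length at most $m/2$. This
is a contradiction.
\end{proof}

For a function $f$ on $\Omega^2$ put $C_f(x_1,x_2,x_3,x_4)=\EE_a\prod_{j=1}^4f(a,x_j)$. Let $f$
and $w:\Omega\to\RR$ be $A$-definable, and let $\tau$ be an $A$-type of pairs. The number
$\lambda=\EE_aw(a)f(a,x)f(a,x')$ is the same for all $(x,x')\in\tau$. Averaging over $\tau$ and
applying the Cauchy--Schwarz inequality in $a$, we get
\begin{equation}\label{e:cs}
\lambda^2\le\|w\|^2\,\EE_{(x,x'),(y,y')\in\tau}C_f(x,x',y,y').
\end{equation}

\begin{lemma}\label{l:kernel}
Let $W\subset\RR^\Omega$ be a $B$-definable subspace whose dimension $D\le n^{1/2}$ is not
moderate. Then there is a moderate symmetric $B$-definable function $f$ on $\Omega^2$ such that
\begin{enumerate}
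\item $|f|\ge1/2$ on some pair free over $B$;
\item $\EE_aw(a)f(a,x)f(a,x')\approx0$ whenever $A$ is a long tuple containing $B$, the function
$w$ is moderate and $A$-definable, $x\notin\cl(A)$ and $x'\notin\cl(Bx)$;
\item if $B$ is empty and $|\Delta|\ge n/Q$, then $\EE_{a,x\in\Delta}f(a,x)^2\ge1/2$.
\end{enumerate}
The same holds for all copies of $f$.
\end{lemma}
\begin{proof}
Changing $D$ by at most $Q$, we may assume that the functions in $W$ vanish on $\cl(B)$. Let $P$
be the projection matrix onto $W$ and $g=nP/\sqrt D$. Then $\|g\|=1$, so $|g|\le Q$ on pairs
free over~$B$. The diagonal of $P$ is constant on fibers, so $P(x,x)\le DQ/n$. Hence
$|g|\le Q\sqrt D$ everywhere.

Let $f=g$ on pairs free over $B$ and $f=0$ elsewhere. This construction commutes with taking
copies. Each row of $g-f$ has at most $Q$ nonzero entries. So $\|g-f\|^2\le Q^3D/n\approx0$,
which gives~(1). In the situation of (3), the restriction of $g$ to $\Delta^2$ is positive
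semidefinite, has rank at most $D$ and has diagonal entries $\sqrt D$. So its mean square is at
least~$1$. The diagonal contributes $D/|\Delta|\approx0$, and (3) follows by~(R3).

Put $G(a,b)=\EE_xf(a,x)f(b,x)$. This differs by at most $2Q^3D/n$ from
$\EE_xg(a,x)g(b,x)=g(a,b)/\sqrt D$. So $|G|\le3Q^3/\sqrt D$ on pairs free over $B$, and clearly
$|G|\le Q^2$ everywhere. For $u\in\Omega^3$ let $F_u(a)=f(a,u_1)f(a,u_2)f(a,u_3)$. Separating
free and non-free pairs, we obtain
$$
\EE_u\|PF_u\|^2=\sqrt D\,\EE_{a,b}\,g(a,b)G(a,b)^3\le\frac{27Q^{10}}{D}+\frac{Q^8D}{n}\approx0.
$$
By (R1), $\|PF_u\|\approx0$ for each $u$ free over~$B$. For any point $z$, the function
$g(\cdot,z)$ lies in $W$ and has squared norm $g(z,z)/\sqrt D\le Q$. So its inner product with
such an $F_u$ is negligible. Replacing $g(\cdot,z)$ by $f(\cdot,z)$ changes this inner product
by at most $Q^5\sqrt D/n$. Thus $C_f(u,z)\approx0$ for all $z$ and all $u$ free over~$B$.

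Now apply \eqref{e:cs} to the $A$-type of $(x,x')$. The point $y$ is uniform in a large fiber,
so $(x,x',y)$ is free over $B$ with probability at least $1-Q^2/n$. This proves~(2).
\end{proof}

\begin{lemma}\label{l:zero}
Theorem~\ref{t:small} holds for empty $A$ and $r=1$, and in this case $L_A$ consists of the
constant functions.
\end{lemma}
\begin{proof}
The second statement follows from the first by Lemma~\ref{l:mix} and primitivity. Suppose the
first fails, and take $f$ from Lemma~\ref{l:kernel} with empty~$B$. There are a point $y_0$ and
a large $y_0$-fiber $\Delta$ such that $|f(x,y_0)|\ge1/2$ for $x\in\Delta$. We check the
conditions of Lemma~\ref{l:growth} with $B=(y_0)$.

Let $\psi$ be the restriction of $f$ to~$\Delta^2$. The norm of $\psi(\cdot,x)$ is the same for
all $x\in\Delta$. So condition (1) follows from parts (2) and (3) of Lemma~\ref{l:kernel}.

Let $A$ be a long tuple containing $y_0$ and let $X=X_1\times\cdots\times X_t\subset\Delta^t$ be
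an $A$-box. Put $G_j(y,y')=\EE_{a\in X_j}f(a,y)f(a,y')$. By Lemma~\ref{l:kernel}(2), we have
$|G_j(y,y')|\le n^{-c}$ for distinct $y,y'$ not both in $\cl(A)$, where the constant $c>0$ does
not depend on $A$, $X_j$ or~$t$. Fix $t\ge2/c$ and set
$$
\Phi(s,x)=n^{-1/2}\sum_{y\in\Omega}f(x,y)\prod_{j=1}^tf(s_j,y),\qquad
w(y)=\prod_{j=1}^tG_j(y,y).
$$
Then
$$
\EE_{s\in X}\Phi(s,x)\Phi(s,x')=\frac1n\sum_{y,y'}f(x,y)f(x',y')\prod_jG_j(y,y')
\approx\EE_yw(y)f(x,y)f(x',y),
$$
because the terms with $y\ne y'$ have a moderate sum. For distinct
$x,x'\in\Delta\setminus\cl(A)$ the right-hand side is negligible by Lemma~\ref{l:kernel}(2).

For $x=x'$ it equals $\EE_{s\in X}\EE_yf(x,y)^2\prod_jf(s_j,y)^2$. For all but a negligible
proportion of $s\in X$ the tuple $(y_0,x,s)$ is free, and so the $xs$-fiber of $y_0$ is large.
For $y$ in this fiber the product is at least $4^{-t-1}$. Hence the average is non-negligible.
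Thus condition (2) holds too, contrary to Lemma~\ref{l:growth}.
\end{proof}

We can now put Lemma~\ref{l:growth} in the form used in the rest of the paper.

\begin{lemma}\label{l:crit}
Let $B$ be a free tuple and $\Phi$ a moderate $B$-definable function on
$\Omega^t\times\Omega$. Suppose that $(B,\Phi)$ and all its copies have the following property:
$$
\EE_{s\in X_1\times\cdots\times X_t}\Phi(s,x)\Phi(s,x')\approx0
$$
whenever $A$ is a long tuple containing $B$, the sets $X_j\subset\Omega$ are $A$-definable of
size at least $n/Q$, and $(x,x')$ is a pair free over $B$ with $x,x'\notin\cl(A)$. Then $\Phi$
is negligible on all tuples free over~$B$.
\end{lemma}
\begin{proof}
Let $\Psi(B's,x)$ be the definable function formed by the copies of~$\Phi$. Take a long tuple
$A$, an $A$-box $X$ of tuples $B's$, and distinct $x,x'\notin\cl(A)$. All but a negligible
proportion of the $B'$ occurring in $X$ are free over $Axx'$. For such $B'$ the pair $(x,x')$ is
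free over $B'$ by (R3), and $x,x'\notin\cl(AB')$. The hypothesis, applied to $AB'$, shows that
$\Psi(\cdot,x)$ and $\Psi(\cdot,x')$ have negligible inner product in $L^2(X)$.

Suppose the conclusion fails, so that $\|\Psi\|$ is non-negligible. The squared norm of
$\Psi(\cdot,x)$ in $L^2(X)$ is the average of $\Psi^2$ over the box $X\times Y$, where $Y$ is the
$A$-fiber of~$x$. View $\Psi^2$ as a kernel acting on the functions of any one point variable.
By Lemmas~\ref{l:mix} and~\ref{l:zero}, we can replace the indicators of the factors of
$X\times Y$ by their mean values, one at a time, with negligible error. So this average is
$\approx\|\Psi\|^2$. Thus $\Psi$ satisfies condition (2) of Lemma~\ref{l:growth} with
$\Delta=\Omega$ and empty~$B$.

The same two lemmas give $\|S\|_\op\approx0$ for a sign matrix~$S$. So the kernel $S^*S$ has
negligible norm, and by (R1) and (R3) it is negligible off the diagonal. Thus $\psi=S$ satisfies
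condition (1), contrary to Lemma~\ref{l:growth}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:small}]
Let $r=1$. If $B$ is free, then each $B$-definable subspace of dimension at most $n^{1/2}$ has
moderate dimension, for otherwise the function of Lemma~\ref{l:kernel} contradicts
Lemma~\ref{l:crit}. Now let $W$ be $A$-definable with $\dim W\le n^{1/3}$, and let $B$ be a
maximal free subtuple of~$A$. The $B$-type of $A$ has moderate size. The sum of the copies of $W$
over the tuples of this $B$-type is $B$-definable and has dimension at most $n^{1/2}$. So
$\dim W$ is moderate. This proves the case $r=1$, even with $n^{1/3}$ in place of $n^{1/6}$.

Let $r>1$ and let $W\subset\RR^{\Omega^r}$ be $A$-definable with $\dim W\le n^{1/6}$. For
$a\in\Omega$ define a bilinear form on $W$ by
$M_a(f,g)=\sum_{u\in\Omega^{r-1}}f(au)g(au)$. Its rank is the dimension of the restriction of
$W$ to $\{a\}\times\Omega^{r-1}$, which is moderate by induction on $r$ applied to~$Aa$. The
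functions $a\mapsto M_a(f,g)$ span an $A$-definable subspace of $\RR^\Omega$ of dimension at most
$n^{1/3}$, so they are constant on the classes of~$\equiv_A$. Hence the number of distinct forms
$M_a$ is moderate. Their sum is positive definite, so $\dim W$ is moderate.
\end{proof}

\section{Strong types}\label{s:strong}

\subsection{Basic properties}
By Theorem~\ref{t:small} and Lemma~\ref{l:mix}, the relation $\equiv_A$ is defined on tuples of
each fixed length, for every tuple~$A$. Its classes play the role of strong types, and we call
them {\it $A$-classes}. They depend only on the set of entries of~$A$.
\begin{enumerate}
\item[(S1)] The relation $u\equiv_Av$ is definable in $(A,u,v)$. The number of $A$-classes is
moderate, and each has non-negligible density in its $A$-type. So by (R2) each $A$-class
contains a tuple independent over $A$ of any given tuple.
\item[(S2)] If $u\equiv_{AB}v$, then $u'B'\equiv_Av'B'$ for any corresponding subtuples $u',v'$
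of $u,v$ and any subtuple $B'$ of $B$, possibly empty.
\item[(S3)] If $u\equiv_Av$ and $x\in\cl(A)$, then $ux$ and $vx$ have the same $A$-type.
\end{enumerate}
For (S1), the copy of $L_A$ over $A'$ is $L_{A'}$, and the size of the class of $u$ is an
$A$-definable function of~$u$. For (S2), the functions $u\mapsto f(u'B')$, $f\in L_A$, form an
$AB$-definable space of moderate dimension, which therefore lies in $L_{AB}$. For (S3), the
functions $u\mapsto[ux\in\tau]$, where $x\in\cl(A)$ and $\tau$ is an $A$-type, span an
$A$-definable space of moderate dimension.

\begin{lemma}\label{l:ind}
Suppose that $u_1\equiv_Au_2$ and that each of the pairs $(v_1,v_2)$, $(u_1,v_1)$, $(u_2,v_2)$
consists of tuples independent over~$A$. Then there is $u$, independent of $v_1v_2$ over $A$,
such that $u\equiv_{Av_1}u_1$ and $u\equiv_{Av_2}u_2$.
\end{lemma}
\begin{proof}
Let $U$ and $C$ be the common $A$-type and $A$-class of $u_1,u_2$. Let $C_j\subset C$ be the
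$Av_j$-class of~$u_j$. By (R2) and (S1) it has non-negligible density in~$U$. Choose $w_1\in C_1$
independent of $v_2$ over $Av_1$, and then $w_2\in C_2$ independent of $v_1w_1$ over $Av_2$. Then
$v_1w_1$ and $v_2w_2$ are independent over~$A$.

Let $V$ be the $A$-type of $v_2w_2$, let $K(vw,u)=[u\equiv_{Av}w]$ on $V\times U$, and let $f$ be
the indicator of~$C_1$. By Lemma~\ref{l:mix} the function $K(f-\pi_Af)$ has negligible norm in
$L^2(V)$. It is $Av_1w_1$-definable, so by (R2) its value at $v_2w_2$ is negligible. This means
that
$$
\frac{|C_1\cap C_2|}{|U|}\approx\frac{|C_1|}{|C|}\cdot\frac{|C_2|}{|U|}.
$$
The right-hand side is non-negligible. By (R2), $C_1\cap C_2$ contains a required tuple.
\end{proof}

\subsection{Averaging}

\begin{lemma}\label{l:avg}
Let $F(u_1,\ldots,u_k,v)$ be a moderate $A$-definable function of tuples. Suppose that, for each
$v$, it depends only on the $Av$-classes of $u_1,\ldots,u_k$. Let $G=\EE_vF$, and let $\bar G$ be
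obtained by averaging $G$ over the $A$-class of each~$u_j$. Then $\|G-\bar G\|\approx0$. In
particular, $G\approx\bar G$ on tuples free over~$A$.
\end{lemma}
\begin{proof}
Define $K(u,vw)$ to be the inverse of the density of the $Av$-class of $w$ if $w$ is free over
$Av$ and $u\equiv_{Av}w$, and to be $0$ otherwise. This kernel is moderate and $A$-definable. If
$u_1$ is free over $Av$, then
$$
F(u_1,\ldots,u_k,v)=\EE_wK(u_1,vw)F(w,u_2,\ldots,u_k,v).
$$
So for fixed $u_2,\ldots,u_k$ the function $G$ is, up to an error of negligible norm, the image
under $K$ of a moderate function. Lemma~\ref{l:mix} applied to $K^*$ gives
$\|(1-\pi_A)K\|_\op\approx0$. Hence averaging over the class of $u_1$ changes $G$ negligibly in
norm. The same is true for each $u_j$, and these averagings are commuting orthogonal
projections.
\end{proof}

\begin{corollary}\label{c:circuit}
There is a tuple $(B,a,b,x)$, where $a,b,x$ are points and $B$ has length at most~$1$, that is
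not free although all its proper subtuples are free.
\end{corollary}
\begin{proof}
Otherwise, by (R3), any four distinct points form a free tuple. Let $S$ be a sign matrix. By
Lemmas~\ref{l:avg} and~\ref{l:zero}, on such tuples $C_S$ differs negligibly from its mean
value, which is zero. Let $A$ be long and let $\tau$ be the $A$-type of a pair of distinct points
outside $\cl(A)$. Two random pairs from $\tau$ share a point with probability at most $4Q/n$. So
by \eqref{e:cs} the function $\Phi=S$ satisfies the hypothesis of Lemma~\ref{l:crit} with $t=1$
and empty~$B$. But $|S|=1$ on free pairs.
\end{proof}

The next lemma says that averaging over classes in one group of variables almost preserves the
property of depending only on classes in the other group.

\begin{lemma}\label{l:comm}
Let $Y=(y_1,\ldots,y_k)$ range over $(\Omega^r)^k$ and let $a,b$ range over~$\Omega$. Let
$N(Y,a,b)$ be a $B$-definable function with $|N|\le1$ that, for each $(a,b)$, depends only on
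the $Bab$-classes of the~$y_j$. Let $P(Y,a,b)$ be obtained by averaging $N$ over the
$BY$-classes of $a$ and~$b$. Then
$$
P(Y,a,b)\approx P(Y',a,b)
$$
whenever $Yab$ and $Y'ab$ are free over $B$ and $y_j\equiv_{Bab}y'_j$ for all~$j$.
\end{lemma}
\begin{proof}
Let $\cH$ be the space of $B$-definable functions $F(Y,a,b)$ that, for each $(a,b)$, depend only
on the $Bab$-classes of the $y_j$, and vanish unless every $y_jab$ is free over~$B$. By (R1) it
suffices to prove that $P$ is at negligible distance from~$\cH$. By (S1), each nonzero value of
$F\in\cH$ is attained on a tuple free over~$B$. So $\max|F|$ is at most a moderate multiple of
$\|F\|$.

For fixed $Y$ we regard functions of $(a,b)$ as kernels. Let $\cM$ be left multiplication by
$NN^*$, that is,
$$
(\cM F)(Y,a,b)=\EE_{a',b'}N(Y,a,b')N(Y,a',b')F(Y,a',b).
$$
Then $0\le\cM\le1$. Put $R=N-P$. There is a negligible $\eta>0$ such that
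$$
\operatorname{dist}(N,\cH)\le\eta,\qquad
\operatorname{dist}(\cM F,\cH)\le\eta\|F\|\quad(F\in\cH),\qquad
\|R\|_\op\le\eta\ \text{ for all }Y.
$$
The first bound follows from (R1). The second follows from (R1) and Lemma~\ref{l:avg} with
$A=Bab$ and $v=a'b'$. The third follows from Lemma~\ref{l:mix}, since $P=\pi_{BY}N\pi_{BY}$.

As $1-\cM$ is a contraction, induction on $l$ gives
\begin{equation}\label{e:iter}
\operatorname{dist}((1-\cM)^lN,\cH)\le(l+1)\eta\qquad\text{for all }l\ge0.
\end{equation}
Fix $Y$. The kernel $P$ has rank at most a moderate number $\rho$, and $\|P\|\le1$. Also
$\|NN^*-PP^*\|_\op\le2\eta$. Therefore, for $l\ge1$,
\begin{align*}
\|(1-NN^*)^lN-(1-PP^*)^lN\|&\le2l\eta,\\
\|(1-PP^*)^lP\|^2&\le\rho\max_{0\le\sigma\le1}\sigma^2(1-\sigma^2)^{2l}\le\rho/l,\\
\|(1-PP^*)^lR-R\|&\le l\,\|PP^*R\|\le l\eta.
\end{align*}
With $l=\lceil\eta^{-1/2}\rceil$ we get $\|(1-\cM)^lN-R\|\approx0$. By \eqref{e:iter}, $R$ is at
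negligible distance from $\cH$, and hence so is $P=N-R$.
\end{proof}

\section{Strong types over two points}\label{s:two}
In this section a free tuple $B$ is fixed and omitted from the notation: types, classes,
closures, freeness and independence are all taken over~$B$. The letters $a,b$ denote points and
the letter $y$ denotes a tuple of a fixed length~$r$.

\begin{lemma}\label{l:F1}
Let the tuples $y_1y_2ab$ and $y_1y_2a'b'$ be free, and let $a\equiv_{y_1y_2}a'$ and
$b\equiv_{y_1y_2}b'$. If $y_1\equiv_{a'b'}y_2$, then $y_1\equiv_{ab}y_2$.
\end{lemma}
\begin{proof}
Write $O_{jk}=[y_j\equiv_{ab}y_k]$. Apply Lemma~\ref{l:comm} to $Y=(y_1,\ldots,y_5)$ and
$$
N=(O_{13}-O_{23})\,O_{45}.
$$
Interchanging $y_1$ and $y_2$ changes the sign of $N$, and hence of~$P$. So $P(Y,a,b)\approx0$
whenever $Yab$ is free and $O_{12}=1$. Consequently, the function
$$
d(y_1,y_2,a,b)=\EE_{y_3,y_4,y_5}P(Y,a,b)^2
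$$
is negligible on the free tuples with $O_{12}=1$.

Put $J(y_1,y_2,a,b)=1$ if there are $a'\equiv_{y_1y_2}a$ and $b'\equiv_{y_1y_2}b$ such that
$y_1y_2a'b'$ is free and $y_1\equiv_{a'b'}y_2$, and put $J=0$ otherwise. By Lemma~\ref{l:avg}
over $y_1y_2$, we have $d(y_1,y_2,a,b)\approx d(y_1,y_2,a',b')$ for such $a',b'$ if $y_1y_2ab$
is free. Therefore
\begin{equation}\label{e:JP}
\|JP\|^2=\EE\,Jd\approx0.
\end{equation}

For $u=(y_1,y_2,y_3)$ define
$$
\Phi(u,a,b)=J(y_1,y_2,a,b)\,(O_{13}-O_{23}).
$$
Given $u$ and $u'=(y'_1,y'_2,y'_3)$, consider the kernel
$K_{uu'}(a,b)=\Phi(u,a,b)\Phi(u',a,b)$. It is the difference of the two pointwise products
$$
J(y_1,y_2,a,b)\,J(y'_1,y'_2,a,b)\,N(uy'_jy'_3,a,b),\qquad j=1,2.
$$
Substitute $N=P+R$. By \eqref{e:JP} the terms with $P$ have negligible mean square. The kernel
$R$ has negligible operator norm by Lemma~\ref{l:mix}. The product of the two factors $J$ is the
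indicator of a disjoint union of moderately many rectangles. So the terms with $R$ also have
negligible operator norm. Thus $\EE_{u,u'}\|K_{uu'}\|_\op^2\approx0$.

Now put $K^{bb'}(u,a)=\Phi(u,a,b)\Phi(u,a,b')$. For any kernel with $|K|\le1$ we have
$\|K\|_\op^4\le\tr((K^*K)^2)\le\|K\|_\op^2$. The average of $\tr((K^*K)^2)$ is the same for the
two families $K_{uu'}$ and $K^{bb'}$: in both cases it is the average of the product of $\Phi$
over the eight triples in $\{u,u'\}\times\{a,a'\}\times\{b,b'\}$. By (R1),
$\|K^{bb'}\|_\op\approx0$ for each free pair $(b,b')$. So $K^{bb'}$ has negligible average over
each rectangle of non-negligible density. The same is true for the copies of~$\Phi$.

By Lemma~\ref{l:crit} with $s=ua$ and $x=b$, the integer-valued function $\Phi$ vanishes on free
tuples. Under the hypothesis of the lemma $J(y_1,y_2,a,b)=1$. Choose $y_3\equiv_{ab}y_1$ free
over $y_1y_2ab$. Then $O_{23}=O_{13}=1$, and so $y_1\equiv_{ab}y_2$.
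\end{proof}

\begin{lemma}\label{l:F2}
Let $yy'aa'b$ be free, $y\equiv_{aa'}y'$ and $a\equiv_ya'$. If $y\equiv_{ab}y'$, then
$y\equiv_{a'b}y'$.
\end{lemma}
\begin{proof}
First we find $y''$ free over $yaa'$ such that
\begin{equation}\label{e:ypp}
y''\equiv_ay\quad\text{and}\quad a\equiv_{yy''}a'.
\end{equation}
Let $\Delta$ be the $y$-class of $a$ and let
$F(a_1,a_2,u)=[u\equiv_{a_1}y]\,[a_1\equiv_{yu}a_2]$. For fixed $u$, it depends only on the
$yu$-classes of $a_1$ and~$a_2$. For each $a_1\in\Delta$, a non-negligible proportion of the
tuples $u$ are free over $ya_1$ and satisfy $u\equiv_{a_1}y$. For such $u$, the $yu$-class of
$a_1$ lies in $\Delta$ and has non-negligible density. So the average of $F$ over
$\Delta\times\Delta\times\Omega^r$ is non-negligible. By Lemma~\ref{l:avg} over $y$, so is
$\EE_uF(a,a',u)$, and $y''$ exists.

For $u,u'\in\Omega^r$ put
$$
H(u,u')=\EE_z[u\equiv_{az}u'],\qquad
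\Theta(u,u')=\EE_z[u\equiv_{az}u']\,[u\equiv_{a'z}u'].
$$
Then $\Theta\le H$. The matrix $\Theta$ is positive semidefinite, being an average of indicators
of equivalence relations. We apply Lemma~\ref{l:avg} to both functions. There is a number
$\alpha$ such that $H(u,u')\approx\alpha$ whenever $uu'$ is free over $a$ and
$u\equiv_au'\equiv_ay$. Also $\Theta\approx\bar\Theta$ on tuples free over $aa'$, where
$\bar\Theta$ is the average of $\Theta$ over $aa'$-classes. The matrix $\bar\Theta$ is again
positive semidefinite.

By \eqref{e:ypp} and Lemma~\ref{l:F1}, the conditions $y\equiv_{az}y''$ and $y\equiv_{a'z}y''$
are equivalent for $z$ free over $yy''aa'$. So $\bar\Theta(y,y'')\approx H(y,y'')\approx\alpha$.
Take $u,u'$ in the $aa'$-class of $y''$ with $uu'$ free over $aa'$. Then
$\bar\Theta(y'',y'')\approx\Theta(u,u')\le H(u,u')\approx\alpha$. Finally,
$$
\Theta(y,y')\approx\bar\Theta(y,y)\ge2\bar\Theta(y,y'')-\bar\Theta(y'',y''),
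$$
and the right-hand side is at least $\alpha$ up to a negligible error. Since
$\Theta(y,y')\le H(y,y')\approx\alpha$, we get $\Theta(y,y')\approx H(y,y')$.

Thus the set of $z$ with $y\equiv_{az}y'$ and $y\not\equiv_{a'z}y'$ has negligible density. It is
$yy'aa'$-definable, so it does not contain~$b$.
\end{proof}

\begin{corollary}\label{c:pure}
Let $c=(a_0,b_0)$, let $abc$ be free, and let each of $y,y'$ be free over $abc$. Suppose that
$$
a\equiv_ya_0,\qquad b\equiv_yb_0,\qquad y\equiv_{ac}y',\qquad y\equiv_{bc}y'.
$$
Then $y\equiv_{ab}y'$.
\end{corollary}
\begin{proof}
Replacing $y$ by a tuple in its $abc$-class changes neither the hypothesis nor the conclusion.
So by (S1) we may assume that $yy'abc$ is free. By (S2), $y$ and $y'$ are equivalent over each of
$a_0b_0$, $a_0a$ and $b_0b$. Lemma~\ref{l:F2} allows us to pass first from $a_0b_0$ to $ab_0$,
and then from $ab_0$ to~$ab$.
\end{proof}

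\section{The proofs of Theorems~\ref{t:base}--\ref{t:w}}\label{s:proofs}

\subsection{Proof of Theorem~\ref{t:gap}}\label{ss:gap}
Take $B,a,b,x$ from Corollary~\ref{c:circuit}, and work over $B$ as in Section~\ref{s:two}. Any
two of the points $a,b,x$ form a free pair, whose closure contains the third. By (S1) there is a
pair $c=(a_0,b_0)$, free over $xab$, with $a_0\equiv_xa$ and $b_0\equiv_xb$. Put $p=(x,a,b,c)$;
this tuple has rank~$4$. Call a point $z$ {\it close to $p$} if
$$
z\notin\cl(p),\qquad z\equiv_{ac}x,\qquad z\equiv_{bc}x.
$$
The same definition applies to every tuple of the type of~$p$.

If $z$ is close to $p$, then $zac$ has the type of $xac$, and so $a\equiv_za_0$. Similarly
$b\equiv_zb_0$. By Corollary~\ref{c:pure}, all points close to $p$ lie in one $ab$-class. By (S3),
the type of $(z,x)$ is the same for all of them. Since closeness is definable in $(z,p)$, this
type is also the same for all tuples of the type of~$p$. It therefore suffices to construct
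tuples $p'$ and $p_1$ of the type of $p$, with first entries $x$ and $x_1$, such that
\begin{equation}\label{e:close}
x_1\text{ is close to }p'\qquad\text{and}\qquad x\text{ is close to }p_1.
\end{equation}
Indeed, then $x\ne x_1$ and the pairs $(x_1,x)$ and $(x,x_1)$ have the same type, contrary to
antisymmetry.\medskip

{\it Construction of $p'$.} Choose $a'b'$ of the $x$-type of $ab$ and independent of $p$
over~$x$. Choose $a^*$ so that $xa'b'a^*$ has the type of $xaba_0$. Then $a^*\equiv_xa'$. By
Lemma~\ref{l:ind} over $x$, there is a point $a'_0$ free over $pa'b'$ with
$a'_0\equiv_{xa'b'}a^*$ and $a'_0\equiv_pa'$. Choose $b'_0$ in the same way, with $a'b'a'_0$ in
place of~$a'b'$. Put $c'=(a'_0,b'_0)$. Then $p'=(x,a',b',c')$ has the type of $p$, the rank of
$pp'$ is $7$, and
\begin{equation}\label{e:side}
a'\equiv_pa'_0,\qquad b'\equiv_pb'_0.
\end{equation}
The tuple $pp'$ has rank zero over each of the $7$-tuples $aca'b'c'$ and $bca'b'c'$, so these
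are free. The tuples $pa'c'$ and $pb'c'$ also have rank~$7$.\medskip

{\it Construction of $p_1$.} Over $acc'$, the points $a'$ and $b'$ are independent, and the pair
$xb$ has rank $1$ and is independent of each of them. By Lemma~\ref{l:ind} there is a pair
$x_1b_1$, independent of $a'b'$ over $acc'$, such that
\begin{equation}\label{e:one}
x_1b_1\equiv_{acc'a'}xb,\qquad x_1b_1\equiv_{acc'b'}xb.
\end{equation}
The tuple $p_1=(x_1,a,b_1,c)$ has the type of~$p$. Its rank over $p'$ is $4$, so it is
independent of~$p'$. By \eqref{e:one} and (S2), the point $x_1$ is close to~$p'$. Moreover,
$x\notin\cl(p_1)$ and $x\equiv_{ac}x_1$. To obtain \eqref{e:close} it remains to prove that
\begin{equation}\label{e:last}
x\equiv_{b_1c}x_1.
\end{equation}

By Lemma~\ref{l:ind} over $bcc'$, there is a point $x_2$ free over $bca'b'c'$ such that
\begin{equation}\label{e:two}
x_2\equiv_{bcc'a'}x,\qquad x_2\equiv_{bcc'b'}x.
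\end{equation}
Put $y=(x,b,c)$, $y_1=(x_1,b_1,c)$ and $y_2=(x_2,b,c)$. Each of $y_1,y_2$ is free over $a'b'c'$.
By \eqref{e:one}, \eqref{e:two} and (S2), both are equivalent to $y$ over $a'c'$ and over $b'c'$.
By \eqref{e:side} we have $a'\equiv_ya'_0$ and $b'\equiv_yb'_0$, and hence the same relations
hold over~$y_1$. Corollary~\ref{c:pure} gives $y_1\equiv_{a'b'}y_2$.

As $x\in\cl(a'b')$, the tuples $y_1x$ and $y_2x$ have the same type by (S3). The relation
$x\equiv_{bc}x_2$ holds by \eqref{e:two}, and it is a definable property of~$y_2x$. The same
property of $y_1x$ is \eqref{e:last}. This contradiction refutes the assumption of
Section~\ref{s:gap}.\qed

\subsection{Proof of Theorem~\ref{t:base}}
We may assume that the constant $\eps$ of Theorem~\ref{t:gap} is rational and at most $1/3$. Put
$\delta=\eps/4$, and increase $c_0$ to an integer with $c_0^\delta>5$. The theorem is then a
consequence of Theorem~\ref{t:gap} and the following lemma.

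\begin{lemma}\label{l:spread}
Let $\X$ be a primitive antisymmetric coherent configuration of degree $n$ with $n^\delta>5$,
and let $h=n^{1-\delta}$. Then either every singleton is an $h$-base, or every set $\Gamma$ with
$n^\eps<|\Gamma|<n^{1-\eps}$ is an $h$-base.
\end{lemma}
\begin{proof}
For a nonempty set $\Gamma$, let $\Lambda$ be the last term of the chain
$\Gamma\subset\Gamma^+\subset\cdots$ and let $Z=\Omega\setminus\Lambda$. Each class of
$\Lambda$-twins has more than $h$ points. By primitivity, the graph $s\cup s^*$ is connected for
each non-reflexive basis relation~$s$.

Suppose that some such $s$ has valency at most~$h$. If $Z\ne\emptyset$, then some point of $Z$ is
joined to $\Lambda$ in $s\cup s^*$, and its class of $\Lambda$-twins has at most $h$ points. So
$Z=\emptyset$, and every singleton is an $h$-base.

Otherwise, there are fewer than $n^\delta$ non-reflexive basis relations, each of size greater
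than $n^{2-\delta}$. Let $n^\eps<|\Gamma|<n^{1-\eps}$ and suppose that $Z\ne\emptyset$. Then both
$\Lambda$ and $Z$ have more than $n^\eps$ points. For a relation $s$, let $\beta(s)$ be the
proportion of its pairs that have one entry in $\Lambda$ and the other in~$Z$. We have
\begin{equation}\label{e:cut}
\beta(\Omega^2)=2|\Lambda||Z|/n^2\ge n^{\eps-1}=n^{4\delta-1}.
\end{equation}

A sign matrix $S$ is skew-symmetric and singular, and its rank modulo $2$ is at least $n-1$. So
the Hermitian matrix $\sqrt{-1}\,S$ has exactly $(n-1)/2$ positive eigenvalues, counted with
multiplicity. Let $E$ be the orthogonal projection onto the sum of their eigenspaces. It is a
polynomial in $S$, hence constant on basis relations. Its diagonal entries equal $q=(n-1)/(2n)$,
and $\sum_{y\ne x}|E(x,y)|^2=q-q^2\ge1/5$. So $|E|^2\ge1/(5n)$ on some non-reflexive basis
relation~$s$, and also on~$s^*$.

The $\Lambda\times Z$ submatrix of $E$ has fewer than $n^\delta$ distinct columns, and its
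singular values are at most~$1$. So the sum of the squared moduli of its entries is at most
$n^\delta$. Hence $\beta(s)|s|\le5n^{1+\delta}$, and $\beta(s)=\beta(s^*)\le5n^{2\delta-1}$.

Suppose there is a triple $(x,y,z)$ whose pairs $(x,y)$, $(y,z)$, $(x,z)$ lie in basis relations
$s_1,s_2,s_3$. In a uniformly random such triple, each of the three pairs is uniform in its
relation, by coherence. So $\beta(s_3)\le\beta(s_1)+\beta(s_2)$. Distance in the graph
$s\cup s^*$ is constant on basis relations, so the diameter is less than~$n^\delta$. It follows
that $\beta\le5n^{3\delta-1}$ for every basis relation. This contradicts \eqref{e:cut}.
\end{proof}

\subsection{Algorithm}
We need two group-theoretic procedures. The first is the usual wreath product step
from~\cite{BL}. The second is a layer-by-layer extension of the kind used in \cite{M,APR}.

\begin{lemma}\label{l:lift}
Let the vertex sets of $T$ and $T'$ be partitioned into classes. Suppose we are given
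$\iso(T_\Delta,T'_{\Delta'})$ for all classes $\Delta,\Delta'$, and a solvable coset $\cC$ of
bijections between the two sets of classes. Then the isomorphisms $T\to T'$ that induce an
element of $\cC$ can be found in polynomial time.
\end{lemma}
\begin{proof}
If some class is isomorphic to no class on the other side, the answer is empty. Otherwise the
data give the isomorphisms between any two classes. By Theorem~\ref{t:solv}, find the subcoset
$\cC_0$ of $\cC$ that takes each class to an isomorphic one. Consider the bijections that induce
an element of $\cC_0$ and restrict to an isomorphism on each class. If there are any, they form a
coset of a group that has the normal subgroup $\prod_\Delta\aut(T_\Delta)$ with solvable
quotient. Generators and a representative are obtained from those of the groups
$\aut(T_\Delta)$ and by lifting those of~$\cC_0$. Now apply Theorem~\ref{t:solv} to $T$, $T'$ and
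this solvable coset.
\end{proof}

\begin{lemma}\label{l:ext}
Let $\Gamma$ be an $h$-base of $T$ and $\Gamma'$ a set of vertices of~$T'$. The isomorphisms
$T\to T'$ taking $\Gamma$ to $\Gamma'$ can be found in polynomial time with at most $n^2$ calls
for the isomorphisms of tournaments on at most $h$ vertices.
\end{lemma}
\begin{proof}
Let $\Gamma_0=\Gamma$ and $\Gamma_{j+1}=\Gamma_j^+$, and define $\Gamma'_j$ in the same way. We
may assume that $|\Gamma_j|=|\Gamma'_j|$ for all~$j$. Let $I_j$ be the solvable coset of
isomorphisms $T_{\Gamma_j}\to T'_{\Gamma'_j}$ taking $\Gamma_l$ to $\Gamma'_l$ for all $l\le j$.
One call gives $I_0$, and $I_j$ is the required set when $\Gamma_j=\Omega$.

Suppose $I_j$ is known. Encode each class $\Delta$ of $\Gamma_j$-twins in
$\Gamma_{j+1}\setminus\Gamma_j$ by the set $\{(\gamma,T(\gamma,x)):\gamma\in\Gamma_j\}$, where
$x\in\Delta$. These sets are distinct, and they form a hypergraph on the product of $\Gamma_j$
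and the set of colors. Do the same for~$T'$. By Theorem~\ref{t:solv}, find the elements of $I_j$
that induce isomorphisms of the two hypergraphs.

Partition $\Gamma_{j+1}$ into the singletons of $\Gamma_j$ and the classes $\Delta$, and
partition $\Gamma'_{j+1}$ similarly. The elements just found give a solvable coset of bijections
between these partitions, and Lemma~\ref{l:lift} yields $I_{j+1}$. Apart from the call for $I_0$,
calls are needed only for pairs of twin classes added at the same step.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:iso}]
Put $m=\lceil c_0\log\log n\rceil$ and $h=n^{1-\delta}$. Inputs of bounded size are handled by
exhaustive search, so we assume that $n\ge c_0$ and $m\le n$.\medskip

\centerline{\bf Tournament Isomorphism Algorithm}\medskip

\noindent{\bf Input:} colored tournaments $T$ and $T'$ on $n$ vertices.

\noindent{\bf Output:} the coset $\iso(T,T')$.\medskip

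\noindent{\bf Step 1.} Find $\X=\X_m(T)$ and $\X'=\X_m(T')$. If they differ in the names of types
or in the data (C1)--(C3) attached to these names, output the empty set. Otherwise recolor the
pairs in $T$ and $T'$ by the names of their types.\medskip

\noindent{\bf Step 2.} If $\X$ is not homogeneous, split each vertex set into the points of one
chosen type and the remaining points. Solve the two subproblems recursively. Output the result of
applying Theorem~\ref{t:solv} to the product of the two cosets.\medskip

\noindent{\bf Step 3.} If $\X$ is homogeneous and imprimitive, take a nontrivial equivalence
relation of $\X$ and the one of $\X'$ with the same names. Find recursively the isomorphisms
between the classes of $T$ and those of $T'$, and between the two quotients. Here a pair of
classes is colored by the set of names occurring on it. Output the result of
Lemma~\ref{l:lift}.\medskip

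\noindent{\bf Step 4.} If $\X$ is primitive, find a tuple $A$ of length less than $m$ and an
$A$-definable $h$-base~$\Gamma$. For each tuple $A'$ of $T'$ whose type has the same name, let
$\Gamma'$ be the union of the corresponding $A'$-fibers, and apply Lemma~\ref{l:ext} with
recursive calls. Output the union of the cosets obtained.\medskip

Isomorphisms preserve the names of types. So Step~1 does not change $\iso(T,T')$, and Steps~2
and~3 are correct. At Step~4, every isomorphism takes $A$ to one of the tuples $A'$, and then it
takes $\Gamma$ to~$\Gamma'$. Thus the union is $\iso(T,T')$. Its group is generated by the groups
of the nonempty cosets and the quotients of their representatives.

To find $\Gamma$, list for each $A$ the $A$-fibers in order of increasing size, and test each
single fiber and the union of each initial segment of the list. All singletons occur among these
candidates. So does a set of size strictly between $n^\eps$ and $n^{1-\eps}$. Indeed, take $A$
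from Theorem~\ref{t:gap}. If no $A$-fiber has such a size, then the fibers of size at most
$n^\eps$ cover more than $n^\eps$ points, and some initial segment covers more than $n^\eps$ and
at most $2n^\eps$ points. By Lemma~\ref{l:spread} the search succeeds, and it takes time
$n^{O(m)}$.

Let $\mu$ be the value of $m$ for the original input. For $n$ up to the size of that input, let
$t(n)$ be the largest running time on at most $n$ vertices. For an absolute constant $c\ge1$, the
time on $n$ vertices is at most $n^{c\mu}$ plus one of
$$
t(n_1)+t(n-n_1),\qquad d^2\,t(n/d)+t(d),\qquad n^{c\mu}\,t(\lfloor n^{1-\delta}\rfloor).
$$
Here $0<n_1<n$, and $3\le d\le n/3$ because a homogeneous antisymmetric configuration has odd
degree. Put $\kappa=(c\mu+2)/\delta$. With $n^\kappa$ in place of $t(n)$, these three expressions
are at most $n^\kappa-n^{\kappa-1}$, $n^\kappa/2$ and $n^{\kappa-2}$ respectively. By induction
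$t(n)=O(n^\kappa)$, and $\kappa=O(\mu)$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:w}}
Perform Step~1 only once, using the classical Weisfeiler--Leman procedure on pairs. Then apply
Steps~2 and~3 recursively to the sections, with the names they inherit. The first two
recurrences above, now with polynomial additive terms, show that this takes polynomial time and
makes polynomially many calls for pairs of primitive sections.

By \cite[Theorem~1.4]{P}, in polynomial time one can test whether the coherent configuration of a
colored tournament is schurian, and find the isomorphisms between two such tournaments. This
settles a call in which both sections are schurian. If exactly one is schurian, they are not
isomorphic. In the remaining case their common degree is at most $w$, and Theorem~\ref{t:iso}
settles the call in time $w^{O(\log\log w)}$.\qed

\end{document}
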